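# The Φ⁴₃ field is a Markov field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Nelson's Markov property for the $\Phi^4_3$ Euclidean field at every coupling. The conditioning is on the sharp boundary σ-algebra, and no regularity of the boundary is assumed. On the torus the property holds for every open set. On $\mathbb R^3$ it holds for every open set, bounded or not, in the whole high-temperature phase, in any nonzero external field, and in the plus and minus states at all temperatures, including the critical one. Consequently the time-zero fields are cyclic and the Hamiltonian generates a Markov semigroup. The same proof gives the global Markov property of $\Phi^4_2$ at all couplings.

## 1. Introduction

### 1.1 Previous results

Nelson [Ne1] based Euclidean field theory on the Markov property: given the field on the boundary of a region, the fields inside and outside are independent. For a half-space this identifies the physical Hilbert space with the $L^2$ space of the time-zero field. The best previous results known to me for these models are as follows.

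- **Free fields.** The property holds for all open sets, on $\mathbb R^d$ (Nelson [Ne2]) and on compact manifolds (Dimock [Di]).
- **Two dimensions.** In finite volume, $P(\phi)_2$ inherits the property from the free field through its local density [Si, Di]. In infinite volume, the property for unbounded sets is called *global*. It does not follow from the local property, even for extremal lattice Gibbs states [Ke]. It was proved for weak trigonometric interactions [AH], for exponential interactions [Ze], and for weakly coupled $\Phi^4_2$ [AHZ].
- **Three dimensions.** The measure is singular with respect to the free field, so the density argument fails. The first result is due to Barashkov and Gunaratnam [BG]. They prove a Markov property and Segal gluing for finite cylinders and tori cut along flat cross-sections.

This leaves open, for $\Phi^4_3$, the case of a ball, and every infinite-volume case, including the half-space at weak coupling.

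### 1.2 The measures

Fix $d\in\{2,3\}$, $\lambda>0$ and $r\in\mathbb R$. Let $\Lambda=\varepsilon\mathbb Z^d/L\mathbb Z^d$, where $L\in\mathbb N$ and $1/\varepsilon\ge32$ is an even integer. On $\Lambda$ write $\int=\varepsilon^d\sum$, $\langle f,g\rangle=\int fg$ and $\phi(f)=\langle\phi,f\rangle$. Kernels are taken with respect to $\int$, and $A(x)=A(x,0)$ for a translation-invariant kernel. Let $\Delta$ be the lattice Laplacian, $G_s=(-\Delta+s)^{-1}$ and $G=G_1$. The usual counterterm is
$$a=-3\lambda G(0)+6\lambda^2\int G(x)^3dx .$$
For functions $U\ge0$ and $h$ on $\Lambda$, define the probability measure
$$\mu_{U,h}(d\phi)\propto\exp\Big(-\int\Big[\tfrac12\phi(-\Delta\phi)+\tfrac\lambda4\phi^4+\tfrac12(r+a+U)\phi^2-h\phi\Big]\Big)d\phi .$$
For constant $h$, let $m(h)$ be the mean of $\phi(0)$ under $\mu_{0,h}$.

A **$\Phi^4_d$ measure** $\mu$ is a limit in law, as a random distribution on $\mathbb M$, of measures $\mu_n=\mu_{0,h_n}$ on lattices $\Lambda_n$. Here $\varepsilon_n\to0$ and the constants $h_n\ge0$ are bounded. Either $L_n=L$ and $\mathbb M=\mathbb R^d/L\mathbb Z^d$, or $L_n\to\infty$ and $\mathbb M=\mathbb R^d$. In the second case we place $\Lambda_n$ in $[-L_n/2,L_n/2)^d$. Every such sequence has a convergent subsequence, by (I6) below. Negative fields are covered by the symmetry $\phi\mapsto-\phi$.

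For unbounded boundaries we use the condition
$$\lim_{\delta\downarrow0}\ \limsup_{n\to\infty}\ \big[m_n(h_n+\delta)-m_n(h_n)\big]=0. \tag{P}$$

The variable $\phi(\nu)\in L^2(\mu)$ is defined for every compactly supported $\nu\in H^{-1}(\mathbb M)$; see (2.1). For closed $A$, let $\mathcal O(A)$ be generated by those $\phi(\nu)$ with $\operatorname{supp}\nu\subset A$. This is the *sharp* σ-algebra used in [Di]. Let $\mathcal E_A$ be the conditional expectation given $\mathcal O(A)$.

For open $D$, let $\mathcal O^\circ(D)$ be generated by $\phi(f)$, $f\in C_c^\infty(D)$. The *germ* σ-algebra is $\mathcal O^+(A)=\bigcap_{\delta>0}\mathcal O^\circ(A^\delta)$, where $A^\delta$ is the open $\delta$-neighbourhood of $A$. All σ-algebras are completed. Mollification shows that $\mathcal O(A)\subset\mathcal O^+(A)$.

### 1.3 New results

**Theorem.** *Let $\mu$ be a $\Phi^4_d$ measure, with $d\in\{2,3\}$ and arbitrary $\lambda>0$, $r\in\mathbb R$.*

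*(a) For every open $\Omega$ and every closed $K$ with compact boundaries,*
$$\mathcal E_{\Omega^c}\,\mathcal E_{\overline\Omega}=\mathcal E_{\partial\Omega},\qquad \mathcal O^+(K)=\mathcal O(K).$$

*(b) If $\mathbb M=\mathbb R^d$ and (P) holds, these identities hold for all open $\Omega$ and all closed $K$. Moreover the tail σ-algebra $\bigcap_R\mathcal O^\circ(\{|x|>R\})$ is trivial.*

**Corollary 1.** *Part (b) applies in each of the following cases.*

1. *Nonzero field: $h_n\to h>0$.*
2. *The whole high-temperature phase: $h_n=0$ and the susceptibilities $m_n'(0)$ are bounded.*
3. *Every plus state, that is, a limit as $h\downarrow0$ of infinite-volume measures (see §8), for every $\lambda$ and $r$.*

**Corollary 2.** *In the situation of (b), the Osterwalder–Schrader Hilbert space is $L^2(\mathcal O(\{x_0=0\}),\mu)$. The vacuum is unique, and it is cyclic for the bounded functions of the time-zero fields. The physical Hamiltonian generates a symmetric Markov semigroup on this space.*

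At weak coupling the infinite-volume $\Phi^4_3$ measure is known to be Euclidean invariant (see [DHYZ]). It is therefore an ergodic Euclidean Markov field in Nelson's sense. I do not address rotation invariance at strong coupling, or curved manifolds.

### 1.4 Method

The lattice measures are Markov. The difficulty is that lattice boundary values might carry information that disappears in the limit, either into high frequencies or to spatial infinity. Proposition 8 shows that this does not happen.

We observe the field through Gaussian noise, as in stochastic localization [El], and control the conditioned measures by the Ding–Song–Sun inequality. Bauerschmidt and Dagallier [BD] used this combination to prove log-Sobolev inequalities. The main new estimate, Proposition 3, compares the influence of an *arbitrary* set with the hitting distribution of a random walk, uniformly in the cutoffs. The comparison with a slightly larger external field adapts an idea of Föllmer and Goldstein for lattice systems [Fö, Go].

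## 2. Inputs

Constants $C$ may depend on $d,\lambda,r$, a bound on the $h_n$, and objects that have been explicitly fixed. They never depend on $\varepsilon$, $L$, or the potentials $U,V$. Inequalities between operators are **pointwise inequalities between kernels**.

Let $\Sigma_{U,h}$ be the covariance of $\mu_{U,h}$, and put $S_U=\Sigma_{U,0}$. We use the following known results.

**(I1) Classical inequalities** [Si]. Increasing functions are positively correlated under $\mu_{U,h}$ (FKG). For increasing $F$ and $B\subset\Lambda$, the expectation of $F$ given $\phi_B$ is increasing in $h$ and in $\phi_B$. The kernel $S_U$ is decreasing in $U$ (Griffiths). The function $m$ is concave on $[0,\infty)$ (GHS).

**(I2) Ding–Song–Sun inequality** ([DSS]; see [BD, §2] for $\phi^4$). For every $h$, of any sign, $0\le\Sigma_{U,h}\le S_U$.

**(I3) Skeleton inequality** [BFS1]. Under $\mu_{U,0}$,
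$$\mathbb E[\phi(x)^3\phi(z)]\ge3S_U(x,x)S_U(x,z)-6\lambda\int S_U(x,y)^3S_U(y,z)\,dy .$$

**(I4) One large mass** ([BFS2]; on the torus, [BD, §4, proof of Proposition 4.1]). There is a constant $s_0\ge1$ with
$$\|S_{s_0}-G\|_{L^1}+\|S_{s_0}-G\|_{L^\infty}\le C .$$
In [BD] the comparison is with $G_{1+s_0}$. This is equivalent, since $G-G_{1+s_0}$ is bounded in both norms.

**(I5) Infrared bound** [FSS]. For constant $h$ and momenta $p\ne0$, $\hat\Sigma_{0,h}(p)\le C|p|^{-2}$.

**(I6) Stability.** For $f\in C_c^\infty$ and constant $h$ in a bounded set, $\mu_{0,h}(\phi(f)^2)\le C$. For $d=3$ and $h=0$ see [GH]. The appendix derives the general statement from the zero-field bound on the unit torus.

Items (I5) and (I6) imply that, for $\nu$ supported in a fixed bounded set,
$$\mu_n(\phi(\nu)^2)\le C\langle\nu,G\nu\rangle . \tag{2.1}$$
Indeed, (I5) handles the momenta $|p|>1$. The momenta $|p|\le1$ carry bounded spectral mass by (I6). For these, $|\hat\nu(p)|^2\le C\langle\nu,G\nu\rangle$, as one sees by pairing $\nu$ with a smooth cutoff of $e^{ipx}$. Passing to the limit in (2.1) defines $\phi(\nu)$ for compactly supported $\nu\in H^{-1}$.

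Put $k(x)=1+|x|^{-1}$ if $d=3$, and $k(x)=1+\log_+|x|^{-1}$ if $d=2$. Define $k_\varepsilon$ by replacing $|x|$ with $\max(|x|,\varepsilon)$. We use these standard facts about the free Green function, for $s\ge1$:

- $G_s\le Ck_\varepsilon$ and $k_\varepsilon\le C_s(G_s+1)$;
- away from the origin, $G_s$ is equicontinuous and converges to its continuum version.

## 3. Noisy observations

Let $\nabla$ be the gradient in $\phi$ with respect to $\langle\cdot,\cdot\rangle$. For $f\ge0$, call a function $F(\phi)$ **$f$-increasing** if $0\le\nabla F\le f$. Then both $F$ and $\phi(f)-F$ are increasing. If $F'$ is $f'$-increasing, two applications of FKG give, as in [New],
$$0\le\operatorname{Cov}_{U,h}(F,F')\le\langle f,\Sigma_{U,h}f'\rangle. \tag{3.1}$$

Let $\xi$ be an independent lattice white noise, of variance $\varepsilon^{-d}$ at each site. For $V\ge0$ put
$$Y_V=V\phi+\sqrt V\,\xi .$$
By Bayes' formula, if $\phi$ has law $\mu_{U,h}$, then its law given $Y_V$ is $\mu_{U+V,h+Y_V}$.

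**Lemma 1.** *Let $F$ be $f$-increasing and $F'$ be $f'$-increasing. Under $\mu_{U,h}$,*
$$0\le\operatorname{Cov}(F,F')-\mathbb E\operatorname{Cov}(F,F'\mid Y_V)\le\langle VS_{U+V}f,\Sigma_{U,h}f'\rangle. \tag{3.2}$$
*Consequently*
$$\Sigma_{U,h}\le S_{U+V}+S_{U+V}V\,\Sigma_{U,h}. \tag{3.3}$$
*Suppose also that $0\le F\le1$, that $h\le h'$ are constants, and that $\mathcal Y$ is either $Y_V$ or $\phi_B$. Then*
$$\big|\mathbb E_{0,h}\operatorname{Var}(F\mid\mathcal Y)-\mathbb E_{0,h'}\operatorname{Var}(F\mid\mathcal Y)\big|\le2\|f\|_1\big(m(h')-m(h)\big). \tag{3.4}$$

*Proof.* Let $M(y)=\mu_{U+V,h+y}(F)$. Its gradient at the site $x$ is the covariance of $F$ and $\phi(x)$. By (3.1) and (I2), $0\le\nabla M\le S_{U+V}f$. Hence $\tilde F(\phi)=\mathbb E_\xi M(V\phi+\sqrt V\xi)$ is $VS_{U+V}f$-increasing. The middle expression in (3.2) equals $\operatorname{Cov}(\tilde F,F')$, so (3.1) proves (3.2). Taking $F,F'$ to be field values and using (I2) gives (3.3).

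For (3.4), couple the two fields so that $\phi\le\phi'$, and use the same noise. Then $F(\phi)\le F(\phi')$. By (I1), the two conditional expectations of $F$ are ordered in the same way. Both differences have mean
$$D=\mu_{0,h'}(F)-\mu_{0,h}(F)\le\|f\|_1(m(h')-m(h)).$$
So $\mathbb EF^2$ and $\mathbb E[\mathbb E(F\mid\mathcal Y)^2]$ each increase by an amount in $[0,2D]$. ∎

## 4. A random-walk bound for arbitrary potentials

### 4.1 A differential inequality

For $\sigma\ge s_0$ define
$$J_\sigma(z)=6\lambda^2S_\sigma(z)^3,\qquad \mathcal L_\sigma u(x)=\int J_\sigma(z)\,[u(x)-u(x+z)]\,dz .$$
Let $V\ge\sigma$, so that $S_V\le S_\sigma\le S_{s_0}\le Ck_\varepsilon$. Integration by parts under $\mu_{V,0}$ gives
$$(-\Delta_x+r+a+V(x))S_V(x,z)+\lambda\,\mathbb E[\phi(x)^3\phi(z)]=\mathrm{Id}(x,z).$$
Insert (I3), and bound $S_V(x,y)^3$ by $S_\sigma(x-y)^3$. By (I4) and $\int G(x)^2dx\le C$, we have $\int J_\sigma\le6\lambda^2\int G(x)^3dx+C$. Also $|S_{s_0}(0)-G(0)|\le C$. Therefore, for a suitable constant $C_0\geq 0$,
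$$(-\Delta+\mathcal L_\sigma+V-W_V)\,S_V\le\mathrm{Id},\qquad W_V(x):=C_0+3\lambda\big(S_{s_0}(0)-S_V(x,x)\big). \tag{4.1}$$
The logarithmic counterterm has been absorbed into $\mathcal L_\sigma$, whose negative generates a Markov jump process.

Apply (3.3) with $h=0$, base potential $s_0$ and added potential $V-s_0$. This gives
$$0\le W_V(x)\le C+C\int S_V(x,z)V(z)\,k_\varepsilon(z-x)\,dz. \tag{4.2}$$
We close the pair (4.1), (4.2) by continuity arguments, in the spirit of [BFS2].

**Lemma 2.** *There is a constant $s_1\ge s_0$ with $\int e^{|x|}S_{s_1}(x)\,dx\le1$.*

*Proof.* Let $w(x)=\exp\sqrt{1+|x|^2}$, where $|x|$ is the torus distance. Then $w(x+z)\le e^{|z|}w(x)$. Also $\Delta w\le Cw$, because $w$ is a minimum of translates of a smooth function with this property. For constant $s\ge s_0$ put $N(s)=\langle w,S_s\rangle$.

Suppose $N(s)\le1$. Using $S_s\le Ck_\varepsilon$ and splitting at $|z|=1$, we find
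$$\int J_s(z)(e^{|z|}-1)\,dz\le C,\qquad \int S_sk_\varepsilon\le CN(s)^{1/4}.$$
The second bound uses $S_sk_\varepsilon\le CS_s^{1/4}k_\varepsilon^{7/4}$, Hölder's inequality, and $\int_{|z|\le1}k_\varepsilon^{7/3}\le C$.

It follows that $\mathcal L_sw\ge-Cw$ and $W_s\le C+CsN(s)^{1/4}$. Pairing (4.1), for $V=\sigma=s$, with $w$ gives
$$\big(s-C-CsN(s)^{1/4}\big)N(s)\le w(0)=e .$$
So there are constants $\eta_0\in(0,1]$ and $s_1$ such that, for $s\ge s_1$, $N(s)\le\eta_0$ implies $N(s)\le\eta_0/2$. On each fixed lattice, $N$ is continuous and tends to zero as $s\to\infty$. Hence $N(s_1)\le\eta_0$. ∎

### 4.2 The comparison walk

From now on put
$$H=-\Delta+\mathcal L_{s_1},\qquad R_s=(H+s)^{-1}\quad(s\ge1).$$
Since $\int J_{s_1}(z)|z|^{1/2}dz\le C$, the symbol of $\mathcal L_{s_1}$ lies between $0$ and $C|p|^{1/2}$. Thus
$$|\hat R_s(p)-\hat G_s(p)|\le C(1+|p|)^{-7/2}.$$
As $d\le3$, the kernel $R_s-G_s$ is uniformly bounded and uniformly $\frac14$-Hölder. So $R_s$ is equicontinuous away from the origin, and
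$$R_s\le Ck_\varepsilon,\qquad k_\varepsilon\le C_s(R_s+1). \tag{4.3}$$
Moreover $R_s$ maps bounded functions to uniformly Lipschitz functions. This follows from $e^{-tH}=e^{t\Delta}e^{-t\mathcal L_{s_1}}$, since the gradient of the heat kernel has $L^1$ norm at most $Ct^{-1/2}$.

Let $X$ be the Markov chain with generator $-H$. Given $V\ge s$, take an independent standard exponential variable $\mathbf e$ and define $\tau$ by $\int_0^\tau V(X_t)dt=\mathbf e$. Then $\tau\le\zeta:=\mathbf e/s$, and
$$\Pi_Vu(x):=E_xu(X_\tau)=(H+V)^{-1}(Vu)(x).$$
The weight in Lemma 2 satisfies $Hw\ge-Cw$. For large $s$ this gives $(H+V)w\ge Vw/2$, so $\Pi_Vw\le2w$. The same holds for translates of $w$. Therefore
$$E_xe^{|X_\tau-x|}\le2e. \tag{4.4}$$

**Proposition 3.** *There is a constant $s_2\ge s_1$ with the following property. Let $V\ge s\ge s_2$ and put $Z=\exp\int_0^\tau W_V(X_t)\,dt\ge1$. Then (4.4) holds,*
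$$E_xZ^2\le2,\qquad E_x(Z-1)\le Cs^{-1/4},$$
*and for all $u\ge0$,*
$$S_V(Vu)(x)\le E_x[Z\,u(X_\tau)]. \tag{4.5}$$

*Proof.* **Step 1: the potential of the path.** We claim that
$$\Xi:=\max_z\int_0^\zeta k_\varepsilon(z-X_t)\,dt\quad\text{satisfies}\quad\|\Xi\|_{L^4(P_x)}\le Cs^{-1/4}. \tag{4.6}$$
For $\ell\in[\varepsilon,1]$, let $\theta_\ell(z)$ be the time spent within distance $\ell$ of $z$ before $\zeta$. By (4.3), $\sup_{x,z}E_x\theta_{2\ell}(z)\le C\ell^{3/2}$. The Markov property then gives
$$E_x\theta_{2\ell}(z)^4\le C\ell^{9/2}E_x\theta_{2\ell}(z).$$
We also have
$$\int E_x\theta_{2\ell}(z)\,dz\le C\ell^d/s,\qquad \max_z\theta_\ell(z)^4\le C\ell^{-d}\int\theta_{2\ell}(z)^4dz .$$
Hence $\|\max_z\theta_\ell(z)\|_4\le Cs^{-1/4}\ell^{9/8}$. Finally, $k_\varepsilon(y)\le C+C\sum_\ell\ell^{-1}1_{|y|\le\ell}$, with the sum over dyadic $\ell\in[\varepsilon,1]$. Since $\sum_\ell\ell^{1/8}\le C$, this proves (4.6).

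**Step 2: a self-improving bound.** Put
$$\beta(V)=\|(H+V)^{-1}W_V\|_\infty=\max_xE_x\int_0^\tau W_V(X_t)\,dt,$$
and suppose $\beta=\beta(V)\le\frac14$. Expanding the exponential and using the Markov property (Khasminskii's lemma) gives
$$E_xZ^2\le(1-2\beta)^{-1}\le2,\qquad E_x(Z-1)\le2\beta .$$
By (4.1), the function $q=S_V(Vu)$ satisfies $q\le\Pi_Vu+(H+V)^{-1}W_Vq$. We may iterate because $\beta<1$. The resulting series is the expansion of $E_x[Zu(X_\tau)]$, so (4.5) holds.

Insert (4.5) into (4.2). Since $Z\ge1$ and $k_\varepsilon\ge1$,
$$W_V(x)\le C\,E_x[Z\,k_\varepsilon(X_\tau-x)].$$
Apply this at the point $X_t$, and use the Markov property and $\exp\int_t^\tau W_V\le Z$. We obtain
$$E_x\int_0^\tau W_V(X_t)\,dt\le C\,E_x\Big[Z\int_0^\tau k_\varepsilon(X_\tau-X_t)\,dt\Big]\le C\,E_x[Z\,\Xi]\le C_1s^{-1/4}.$$
Thus $\beta(V)\le\frac14$ implies $\beta(V)\le C_1s^{-1/4}$.

**Step 3: continuity.** Choose $s_2$ so large that (4.4) holds and $C_1s_2^{-1/4}\le\frac18$. On a fixed lattice, $t\mapsto\beta(V+t)$ is continuous. It tends to zero as $t\to\infty$, because $W_{V+t}\le C_0+3\lambda S_{s_0}(0)$. By Step 2 it takes no value in $(\frac18,\frac14]$. Hence $\beta(V)\le\frac14$, and all conclusions of Step 2 hold. ∎

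**Lemma 4.** *For $s=s_2$, $(S_s*S_s)(x)\le Ce^{-|x|/2}$. Moreover $\Sigma_{U,h}\le S_0\le Ck_\varepsilon$ for all $U,h$.*

*Proof.* Lemma 2 and $S_s\le Ck_\varepsilon$ give $\int e^{|x|}S_s(x)^2dx\le C$. The first claim follows by Cauchy–Schwarz. Applying (3.3) twice gives
$$S_0\le S_s+s\,S_s*S_s+s^2\,S_s*S_s*S_0 .$$
By (I6) at $h=0$, translation invariance and Cauchy–Schwarz, $\int_QS_0\le C$ for every unit cube $Q$. So the last two terms are bounded. ∎

## 5. The influence of an arbitrary set

The next lemma supplies an interacting substitute for harmonic measure.

**Lemma 5.** *Fix $0\le f\in C_c^\infty$. For every $B\subset\Lambda$ there is a function $g_B\ge0$, supported on $B$, with the following properties. The constants do not depend on $B$.*

*(a) For all $U,h$ and all bounded $f$-increasing $F$,*
$$\operatorname{Var}_{U,h}\big(\mathbb E_{U,h}[F\mid\phi_B]\big)\le\langle g_B,\Sigma_{U,h}f\rangle .$$

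*(b) $\int_Qg_B\le C$ for every unit cube $Q$.*

*(c) For each $\eta>0$ we can write $g_B=g'+g''$ with $g',g''\ge0$, $R_{s_2}g'\le C_\eta$, and $\int_Qg''\le\eta$ for every unit cube $Q$.*

*Proof.* Let $s=s_2$, $V=T1_B$ and $g=VS_Vf$. By (3.3) and Lemma 4,
$$S_Vf\le S_{V+s}(f+sS_0f)\le CS_{V+s}1 .$$
Use the symmetry of $S_{V+s}$ and Proposition 3 for the potential $V+s$. For $u\ge0$ and $N\ge1$ this gives
$$\langle g,u\rangle\le C\int E_x[Zu(X_\tau)]\,dx\le CN\langle\omega,u\rangle+C\int E_x[Z1_{Z>N}\,u(X_\tau)]\,dx .$$
Here $\omega=(V+s)q$ and $q=(H+V+s)^{-1}1\le1/s$.

Since $R_s(Vq)=1/s-q$, we have $R_s\omega\le2/s$. By (4.4), $\int_Q\omega=\int P_x(X_\tau\in Q)\,dx\le C$. Hölder's inequality, $E_xZ^2\le2$ and (4.4) give
$$E_x[Z1_{Z>N};X_\tau\in Q]\le CN^{-1/2}e^{-\operatorname{dist}(x,Q)/4}.$$
So $g$ satisfies (b). It satisfies (c) with $g'=\min(g,CN\omega)$ and $N$ large. Both bounds are uniform in $T$.

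Let $g_B$ be a limit point of $g$ as $T\to\infty$ on the fixed lattice. It inherits (b) and (c). By (3.2) with $F'=F$,
$$\operatorname{Var}_{U,h}(\mathbb E[F\mid Y_V])\le\langle g,\Sigma_{U,h}f\rangle .$$
Since $Y_V/T$ is $\phi_B$ plus independent noise tending to zero, $\mathbb E[F\mid Y_V]\to\mathbb E[F\mid\phi_B]$ in $L^2$. This proves (a). ∎

## 6. Noisy observations pass to the limit

Call a finite, compactly supported measure $\rho$ on $\mathbb M$ a **Kato measure** if
$$\lim_{\ell\downarrow0}\sup_x\int_{|x-z|\le\ell}k(x-z)\,\rho(dz)=0 .$$
Let $\pi_n$ map each point to a nearest point of $\Lambda_n$, and let $\rho_n$ be the density of the image of $\rho$ under $\pi_n$. Then $\rho_n\to\rho$ weakly. Since $k_{\varepsilon_n}(x-\pi_nz)\le2k(x-z)$,
$$\sup_n\|k_{\varepsilon_n}*\rho_n\|_\infty<\infty,\qquad\lim_{\ell\downarrow0}\limsup_n\sup_x\int_{|x-z|\le\ell}k_{\varepsilon_n}(x-z)\rho_n(z)\,dz=0. \tag{6.1}$$

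For $b>0$, let $\mathcal U_n(b)$ be the set of $u:\Lambda_n\to[0,b]$ such that
$$u\le S_V\big(b(1+\rho_n)+Vu\big)\quad\text{for all }V\ge0 .$$
This set is closed under averaging. By (3.3), it contains $\Sigma_{U,h}f$ whenever $0\le f\le b(1+\rho_n)$ and $S_0f\le b$.

**Lemma 6.** *Fix $\rho$ and $b$. For $u\in\mathcal U_n(b)$ and $s\ge s_2$, put $v=\Pi_{s+s^2\rho_n}u$. Then $0\le v\le b$ and*
$$u\le v+Cs^{-1/4},\qquad\langle\rho_n,|u-v|\rangle\le Cs^{-1/4}.$$
*For fixed $s$, any sequence of such functions $v$, with $n\to\infty$, has a subsequence converging locally uniformly to a continuous function.*

*Proof.* Let $V=s+s^2\rho_n$, so that $1+\rho_n\le V/s$. Proposition 3 gives
$$u(x)\le2b/s+E_x[Zu(X_\tau)]\le v(x)+Cs^{-1/4}.$$
The function $v$ solves
$$(H+s)v=su+s^2\rho_n(u-v). \tag{6.2}$$
Pair this with a fixed smooth, compactly supported $\psi$ that equals $1$ on the supports of the $\rho_n$. Since $\|H\psi\|_1\le C$, we get $\langle\rho_n,v-u\rangle\le C/s$. The second bound now follows from $|u-v|=(v-u)+2(u-v)_+$.

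For compactness, apply $R_s$ to (6.2). The term $R_s(su)$ is uniformly Lipschitz. In the other term, split the kernel of $R_s$ by a continuous cutoff at distance $\ell$. The near part is uniformly small by (4.3) and (6.1), and the far part is equicontinuous. The Arzelà–Ascoli argument applies. ∎

Let $\mathcal C$ be the class of functions $F=\Psi(\phi(f_1),\dots,\phi(f_j))$, where $0\le f_i\in C_c^\infty$ and $\Psi:\mathbb R^j\to[0,1]$ is smooth and increasing with bounded gradient. Such an $F$ is $f$-increasing for $f$ a multiple of $\sum f_i$.

This class is closed under products. Its members with $\operatorname{supp}f\subset D$ generate $\mathcal O^\circ(D)$, so they span a dense subspace of $L^2(\mathcal O^\circ(D))$. We write $\mathbb E_n$ for expectation under $\mu_n$, including any noise.

**Lemma 7.** *For a Kato measure $\rho$, $T>0$ and $F\in\mathcal C$,*
$$\mathbb E_\mu\operatorname{Var}\big(F\mid\mathcal O(\operatorname{supp}\rho)\big)\le\liminf_n\mathbb E_n\operatorname{Var}(F\mid Y_{T\rho_n}).$$

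*Proof.* The case $\rho=0$ is immediate. Otherwise choose an orthonormal basis $(e_i)$ of $L^2(\rho)$ consisting of continuous functions. Let $P_N$ be the orthogonal projection in $L^2(\rho_n)$ onto the span of $e_1,\dots,e_N$. Define the operator $\mathsf K_{U,h}w=\Sigma_{U,h}(w\rho_n)$ on $L^2(\rho_n)$.

**Step 1: uniform compactness.** We claim that
$$\alpha_{N,n}:=\sup_{U,h}\|(1-P_N)\mathsf K_{U,h}\|\to0\quad\text{as }N,n\to\infty. \tag{6.3}$$
Take any sequence with $N,n\to\infty$, together with arbitrary $U,h$ and $w$.

First suppose $0\le w\le b$ for a fixed $b$. By Lemma 4 and (6.1), $u=\mathsf K_{U,h}w$ lies in $\mathcal U_n(Cb)$. By Lemma 6, $u$ is within $C_bs^{-1/8}$ of $v$ in $L^2(\rho_n)$. Along a subsequence, $v$ converges locally uniformly to a continuous function. That function can be approximated in $L^2(\rho)$ by a finite combination of the $e_i$. By weak convergence, the same approximation works in $L^2(\rho_n)$ for large $n$. Since $s$ is arbitrary, $\|(1-P_N)u\|\to0$. By linearity this extends to $|w|\le b$.

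Now suppose only $\|w\|_{L^2(\rho_n)}\le1$. The part $w''=w1_{|w|>b}$ has $L^1(\rho_n)$ norm at most $1/b$. Split the kernel $\Sigma_{U,h}\le Ck_\varepsilon$ at distance $\ell$. By Schur's test and (6.1), the near part has small operator norm for small $\ell$ and large $n$. The far part maps $w''$ to a function bounded by $C_\ell/b$. Choosing first $\ell$ and then $b$ proves (6.3).

**Step 2: finitely many coordinates suffice.** On the support of $\rho_n$ put $y=Y_{T\rho_n}/(\sqrt T\rho_n)$. Then $y$ is $\sqrt T\phi$ plus a standard Gaussian vector in $L^2(\rho_n)$.

The Hessian of minus the log-density of $y$ is $1-T\mathsf K$, where $\mathsf K$ is the covariance operator of $\phi$ given $y$. This is one of the operators $\mathsf K_{U,h}$. So if $T\alpha_{N,n}\le\frac12$, the Hessian is at least $\frac12$, as a quadratic form, on the range of $1-P_N$.

Let $M(y)=\mathbb E_n[F\mid y]$. For a unit vector $e$ in that range, Cauchy–Schwarz gives
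$$|\partial_eM|^2=T\operatorname{Cov}(F,\phi(e\rho_n)\mid y)^2\le T\alpha_{N,n}.$$
The Brascamp–Lieb inequality [BL], applied conditionally on $P_Ny$, yields $\operatorname{Var}(M\mid P_Ny)\le2T\alpha_{N,n}$. Therefore
$$\mathbb E_n\operatorname{Var}(F\mid P_Ny)\le\mathbb E_n\operatorname{Var}(F\mid y)+2T\alpha_{N,n}. \tag{6.4}$$

**Step 3: the limit at fixed $N$.** Observing $P_Ny$ amounts to observing $\sqrt T(\phi(e_i\rho_n))_{i\le N}$ plus an independent Gaussian vector whose covariance tends to the identity.

By (6.1) and the convergence of $G$ away from the origin, $e_i\rho\in H^{-1}$, and for every $\psi\in C_c^\infty$,
$$\langle e_i\rho_n-\psi,\,G(e_i\rho_n-\psi)\rangle\to\|e_i\rho-\psi\|_{H^{-1}}^2 .$$
Approximate $e_i\rho$ by such $\psi$ and use (2.1). This shows that $(F,(\phi(e_i\rho_n))_{i\le N})$ converges in law to $(F,(\phi(e_i\rho))_{i\le N})$.

Let $p_n$ be the density of the observed vector, and let $q_n$ be $p_n$ times the conditional expectation of $F$. Because of the Gaussian noise, both converge pointwise to their continuum versions $p$ and $q$. We have $0\le q_n\le p_n$, and $p_n\to p$ in $L^1$ by Scheffé's lemma. Hence $\int q_n^2/p_n\to\int q^2/p$.

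So the left side of (6.4) converges to the expected conditional variance of $F$ given a noisy version of $(\phi(e_i\rho))_{i\le N}$. That quantity is at least $\mathbb E_\mu\operatorname{Var}(F\mid\mathcal O(\operatorname{supp}\rho))$. Now let $N\to\infty$. ∎

## 7. No information is lost in the limit

**Proposition 8.** *Let $A\subset\mathbb M$ be closed. Let $A_n\subset\Lambda_n$ be sets such that every limit of points $x_j\in A_{n_j}$, with $n_j\to\infty$, lies in $A$. Assume that the $A_n$ are uniformly bounded, or that (P) holds. Then for every $F\in\mathcal C$,*
$$\mathbb E_\mu\operatorname{Var}(F\mid\mathcal O(A))\le\liminf_n\mathbb E_n\operatorname{Var}(F\mid\phi_{A_n}).$$

*Proof.* Pass to a subsequence along which the lower limit is a limit. We are then free to take further subsequences. Let $F$ be $f$-increasing, with $\operatorname{supp}f$ containing the supports of its test functions. Fix $b$ with $f\le b$ and $S_0f\le b$ for all $n$. Fix $\eta>0$.

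**Step 1: reduction to a bounded set.** We construct constants $h'_n\ge h_n$ and uniformly bounded sets $B_n$ such that, for large $n$,
$$m_n(h_n')-m_n(h_n)\le\eta, \tag{7.1}$$
$$\mathbb E_n\operatorname{Var}(F\mid\phi_{B_n})\le\mathbb E_n\operatorname{Var}(F\mid\phi_{A_n}), \tag{7.2}$$
$$\langle g_{B_n}1_{B_n\setminus A_n},\psi_n\rangle\le\eta,\qquad\text{where }\psi_n=\Sigma_{0,h'_n}f. \tag{7.3}$$
If the $A_n$ are uniformly bounded, take $B_n=A_n$ and $h'_n=h_n$.

Otherwise $\mathbb M=\mathbb R^d$. By (P), choose $\delta>0$ with $m_n(h_n+\delta)-m_n(h_n)\le\eta$ for large $n$. The mean value theorem gives $h'_n\in[h_n,h_n+\delta]$ with
$$\int\Sigma_{0,h_n'}(x)\,dx=\frac{dm_n}{dh}(h'_n)\le\eta/\delta .$$
Thus (7.1) holds, and $\|\psi_n\|_1\le\|f\|_1\eta/\delta$. Apply (3.3) twice with $V=s_2$, and use Lemmas 2 and 4:
$$\psi_n\le Ce^{-|\cdot|/2}+Ce^{-|\cdot|/2}*\psi_n .$$
Summing over a partition into unit cubes gives $\sum_Q\max_Q\psi_n\le C(1+\eta/\delta)$.

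Let $R$ be an integer with $\operatorname{supp}f\subset\{|x|<R\}$. Consider the shells $D_j=\{j\le|x|<j+1\}$ for $R\le j<2R$. Each unit cube meets a bounded number of them. So for some $j=j_n$,
$$\sum_{Q\cap D_j\ne\emptyset}\max_Q\psi_n\le C(1+\eta/\delta)/R .$$
Put $B_n=(A_n\cap\{|x|<j_n\})\cup D_{j_n}$. By Lemma 5(b), (7.3) holds if $R$ is fixed large enough. The shell separates $\operatorname{supp}f$ from the outside. By the lattice Markov property, $\mathbb E_n[F\mid\phi_{A_n\cup B_n}]=\mathbb E_n[F\mid\phi_{B_n}]$, which gives (7.2).

**Step 2: a Kato measure on $A$.** The sets $B_n$ are uniformly bounded. By Lemma 5(b), Lemma 5(c) and (4.3), we can write
$$g_{B_n}1_{A_n}=g'_n+g''_n,\qquad\int g''_n\le\eta,\qquad\sup_n\|k_{\varepsilon_n}*g_n'\|_\infty<\infty,$$
with both parts nonnegative. Along a subsequence, $g'_n$ converges weakly to a compactly supported measure $\gamma$ on $A$. Truncating $k$ and passing to the limit shows that $k*\gamma$ is bounded.

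Hence $\int_{|x-z|\le\ell}k(x-z)\gamma(dz)\to0$ for each $x$ as $\ell\downarrow0$. By Egorov's theorem, the convergence is uniform on a compact set $E\subset A$ with $\gamma(E^c)\le\eta$. Put $\rho=\gamma|_E$.

The measure $\rho$ is Kato. Indeed, if $x'$ is a point of $E$ nearest to $x$, then $|x'-z|\le2|x-z|$ and $k(x-z)\le2k(x'-z)$ for all $z\in E$.

**Step 3: a strong observation along $\rho$ suffices.** In this step the field has law $\mu_{0,h_n'}$, with expectation $\mathbb E'_n$. Let $Y=Y_{T\rho_n}$ and
$$u_n=\mathbb E_n'\big[\Sigma_{T\rho_n,\,h_n'+Y}f\big].$$
Apply Lemma 5(a) to the law of $\phi$ given $Y$, and average:
$$\mathbb E_n'\operatorname{Var}(F\mid Y)\le\mathbb E_n'\operatorname{Var}(F\mid Y,\phi_{B_n})+\langle g_{B_n},u_n\rangle\le\mathbb E_n'\operatorname{Var}(F\mid\phi_{B_n})+\langle g_{B_n},u_n\rangle. \tag{7.4}$$

We have $u_n\in\mathcal U_n(b)$. The first inequality in (3.2) gives $u_n\le\psi_n$. The statistic $T^{-1}\int Y$ estimates $\phi(\rho_n)$ with mean square error $\rho(\mathbb M)/T$. By Cauchy–Schwarz,
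$$\langle\rho_n,u_n\rangle=\mathbb E_n'\operatorname{Cov}(\phi(\rho_n),\phi(f)\mid Y)\le\big(b\|f\|_1\,\rho(\mathbb M)/T\big)^{1/2}.$$
Fix $T$ so that this is at most $\eta$.

Let $v_n$ be the function that Lemma 6 associates with $u_n$ and a fixed $s$. The $v_n$ are precompact and take values in $[0,b]$. Since $g_n'\to\gamma$ and $\rho_n\to\rho$ weakly,
$$\limsup_n\langle g'_n-\rho_n,v_n\rangle\le b\,\gamma(E^c)\le b\eta .$$
The two estimates of Lemma 6 then give
$$\limsup_n\langle g_n',u_n\rangle\le\limsup_n\langle\rho_n,u_n\rangle+b\eta+C's^{-1/4},$$
with $C'$ independent of $s$. Let $s\to\infty$, and add the contributions of $g_n''$ and of (7.3):
$$\limsup_n\langle g_{B_n},u_n\rangle\le2(1+b)\eta. \tag{7.5}$$

**Step 4: conclusion.** By (3.4) and (7.1), replacing $h_n'$ by $h_n$ changes each of the two outer conditional variances in (7.4) by at most $2\|f\|_1\eta$. With (7.2) and (7.5), this gives
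$$\limsup_n\mathbb E_n\operatorname{Var}(F\mid Y_{T\rho_n})\le\lim_n\mathbb E_n\operatorname{Var}(F\mid\phi_{A_n})+\big(2+2b+4\|f\|_1\big)\eta .$$
By Lemma 7 and $\operatorname{supp}\rho\subset A$, the left side is at least $\mathbb E_\mu\operatorname{Var}(F\mid\mathcal O(A))$. Let $\eta\downarrow0$. ∎

## 8. Proofs of the main results

**Proof of the Theorem.** Let $K$ be closed, with compact boundary in case (a). Let $F\in\mathcal C$, and let $D$ be the union of the supports of its test functions.

For every $\delta>0$, $\mathbb E_\mu[F\mid\mathcal O^+(K)]$ can be approximated in $L^2(\mu)$ by bounded continuous functions of finitely many fields smeared in $K^\delta$. Put $K_n=\Lambda_n\cap K^{\delta_n}$. By weak convergence, if $\delta_n\downarrow0$ slowly enough,
$$\limsup_n\mathbb E_n\operatorname{Var}(F\mid\phi_{K_n})\le\mathbb E_\mu\operatorname{Var}(F\mid\mathcal O^+(K)). \tag{8.1}$$

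Let $A_n$ consist of the points of $K_n$ that lie in $D$ or have a neighbour outside $K_n$. By the lattice Markov property,
$$\mathbb E_n[F\mid\phi_{K_n}]=\mathbb E_n[F\mid\phi_{A_n}].$$
The limit points of the $A_n$ lie in $A=\partial K\cup(K\cap D)$. If $\partial K$ is compact, then $K$ or its complement is bounded, so the $A_n$ are uniformly bounded. Thus Proposition 8 applies in both cases of the theorem. Together with (8.1) it gives
$$\mathbb E_\mu\operatorname{Var}(F\mid\mathcal O(A))\le\mathbb E_\mu\operatorname{Var}(F\mid\mathcal O^+(K)).$$
Since $\mathcal O(A)\subset\mathcal O(K)\subset\mathcal O^+(K)$, this forces
$$\mathbb E_\mu[F\mid\mathcal O^+(K)]=\mathcal E_KF=\mathcal E_{\partial K\cup(K\cap D)}F. \tag{8.2}$$
The span of $\mathcal C$ is dense, so $\mathcal O^+(K)=\mathcal O(K)$.

Now take $K=\Omega^c$. If $D\subset\Omega^\delta$, then $\partial K\cup(K\cap D)\subset(\partial\Omega)^\delta$. By (8.2) and density, $\mathcal E_{\Omega^c}$ maps $L^2(\mathcal O^\circ(\Omega^\delta))$ into $L^2(\mathcal O^\circ((\partial\Omega)^\delta))$.

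If $F\in L^2(\mathcal O(\overline\Omega))$, this applies for every $\delta$. Hence $\mathcal E_{\Omega^c}F$ is measurable for $\mathcal O^+(\partial\Omega)$, which equals $\mathcal O(\partial\Omega)$ by what we have just proved. Therefore $\mathcal E_{\Omega^c}\mathcal E_{\overline\Omega}=\mathcal E_{\partial\Omega}$.

Finally, let $\mathcal T$ be the tail σ-algebra. Take $A_n=\{x\in\Lambda_n:|x|>\ell_n\}$ with $\ell_n\to\infty$ slowly. As in (8.1),
$$\limsup_n\mathbb E_n\operatorname{Var}(F\mid\phi_{A_n})\le\mathbb E_\mu\operatorname{Var}(F\mid\mathcal T).$$
Proposition 8 with $A=\emptyset$ gives $\operatorname{Var}_\mu F\le\mathbb E_\mu\operatorname{Var}(F\mid\mathcal T)$. So $\mathbb E_\mu[F\mid\mathcal T]$ is constant for all $F\in\mathcal C$, and $\mathcal T$ is trivial. ∎

**Proof of Corollary 1.** The functions $m_n$ are concave on $[0,\infty)$ and vanish at $0$. By (I6) they are locally bounded, uniformly in $n$. In case 1 the bracket in (P) is at most $\delta\,m_n(h_n)/h_n\le C\delta$. In case 2 it is at most $\delta\,m_n'(0)\le C\delta$.

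For case 3, take any $(\varepsilon_n,L_n)\to(0,\infty)$ along which, for every $j$, the measures with field $1/j$ converge to some $\mu^{(j)}$ and $m_n(1/j)\to m^{(j)}$. Such sequences exist by diagonal extraction. By (I1) and (I6), the $\mu^{(j)}$ decrease stochastically to a limit $\mu_+$, which is the plus state. Likewise $m^{(j)}\downarrow m_+$.

Put $h_n=1/j_n$, with $j_n\to\infty$ slowly. Then $\mu_n\to\mu_+$ and $m_n(h_n)\to m_+$. For $\delta<1/j$ we have $\limsup_nm_n(h_n+\delta)\le m^{(j)}$. This proves (P). ∎

**Proof of Corollary 2.** The measure $\mu$ inherits from the lattice its invariance under translations and under the time reflection $\Theta$. Let $\mathcal E_0=\mathcal E_{\{x_0=0\}}$.

An element of $H^{-1}$ supported on $\{x_0=0\}$ has the form $\delta_0\otimes g$, so it is fixed by the reflection [Di, Lemma 3]. Hence $\Theta\mathcal E_0=\mathcal E_0\Theta=\mathcal E_0$. Mollifying $g$ shows that $\mathcal O(\{x_0=0\})$ is generated by the time-zero fields $\phi(\delta_0\otimes g)$, $g\in C_c^\infty(\mathbb R^{d-1})$.

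For $F,F'\in L^2(\mathcal O(\{x_0\ge0\}))$, the Theorem gives
$$\int\overline{\Theta F}\,F'\,d\mu=\int\overline{\mathcal E_0F}\;\mathcal E_0F'\,d\mu .$$
So $\mathcal E_0$ induces a unitary map from the Osterwalder–Schrader space onto $L^2(\mathcal O(\{x_0=0\}),\mu)$. It sends the vacuum to the constant $1$, which is cyclic for the bounded multiplication operators.

Under this map, $e^{-tH_{\rm phys}}$ becomes $\mathcal E_0T_t$, where $T_t$ is time translation. This self-adjoint operator preserves positivity and fixes $1$. Tail triviality implies mixing, so its only invariant vectors are the constants. ∎

## Appendix. The moment bound (I6)

We start from the known fact that, for every $r$, the zero-field susceptibility on the unit torus is bounded uniformly in $\varepsilon$ (see [BD, §1] and [GH]). This is all that Lemma 4 needs when $L=1$. Proposition 3 does not use (I6).

Give the tori of sides $1$ and $L$ the same bare mass. Their counterterms differ by a bounded amount, which can be absorbed in $r$ and a constant potential. Let $p_L(h)$ be $L^{-d}$ times the logarithm of the partition function in the constant field $h$.

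The transfer operator $\mathsf T$ in each coordinate direction is positive, so $\operatorname{Tr}\mathsf T^{L/\varepsilon}\le(\operatorname{Tr}\mathsf T^{1/\varepsilon})^L$. Using this in each direction gives $p_L\le p_1$. By (I2), $p_1(h)-p_1(0)\le Ch^2$. Differentiating in an added mass $s$ and letting $s\to\infty$ gives
$$p_1(0)-p_L(0)=\tfrac12\int_0^\infty\big(S^{(1)}_s(0)-S^{(L)}_s(0)\big)\,ds ,$$
where the superscript is the side of the torus. We bound this integral from above.

Let $s\ge s_2$. On the unit torus, apply (3.3) and (4.5) with base potential $s$ and added potential $T1_B$, where $B=\{|z|\ge\frac14\}$. Let $T\to\infty$. The resulting Dirichlet two-point function in the ball is at most $S^{(L)}_s$, by Griffiths' inequality. Hence
$$S_s^{(1)}(0)-S_s^{(L)}(0)\le2\max_{|z|\ge1/4}S_s^{(1)}(z).$$

Next let $|z|\ge\frac18$, and repeat the argument with $B=\{y:\frac1{32}\le|y-z|\le\frac1{16}\}$. This set separates $z$ from $0$, so the Dirichlet term vanishes. Choose a smooth $w\ge0$ with $w(z)=0$ and $w=1$ on $B$. With $V=s+T1_B$,
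$$P_z(X_\tau\in B)\le\Pi_Vw(z)=-(H+V)^{-1}Hw(z)\le C/s .$$
Thus $S_s^{(1)}(z)\le Cs^{-1/2}\max_BS^{(1)}_s$. Three iterations bound the integrand by $Cs^{-3/2}$.

For $s\le s_2$, the integrand is at most $S^{(1)}_0(0)-S^{(1)}_{s_2}(0)+C$. By (3.3) and Lemma 4, this is at most $C\int k_\varepsilon^2+C\le C$.

Altogether, $0\le p_L(h)-p_L(0)\le C(1+h^2)$. The chessboard estimate [FILS] gives
$$\mu_{0,h}\big(e^{\pm\phi(f)}\big)\le\exp\int\big[p_L(h\pm f(x))-p_L(h)\big]dx\le C ,$$
which proves (I6). ∎
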